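\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tg}{\tilde{g}}
\newcommand{\ttau}{\tilde{\tau}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Axiom A approximation of time-one maps]{Axiom A approximation of time-one maps of Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the time-one map of every Anosov flow is a $C^1$ limit of structurally stable Axiom A diffeomorphisms with a proper attractor. In particular, it is never robustly transitive. This answers a question of Palis and Pugh in the $C^1$ topology.
\end{abstract}

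\maketitle

\section{Introduction}

Much of the theory of partial hyperbolicity grew out of the study of perturbations of time-one maps of Anosov flows. The geodesic flow of a hyperbolic surface gave the first non-hyperbolic stably ergodic diffeomorphism \cite{GPS}, and Bonatti and D\'iaz \cite{BD} found robustly transitive diffeomorphisms arbitrarily close to the time-one map of any transitive Anosov flow. Neither result says whether the time-one map itself can be robustly transitive. A related and older question, from the 1974 list of Palis and Pugh \cite{PP}, is whether it can be approximated by Axiom A diffeomorphisms. Such an approximation is easy for a suspension with constant roof, where the map fibers over a rotation of the circle. A geodesic flow does not even have a cross section.

The closest earlier results are the following. Bonatti and Guelman \cite{BG} associated to every transitive Anosov flow in dimension three a structurally stable diffeomorphism, with one attractor and one repeller, that moves points along the orbits of an equivalent flow. Their construction does not make it close to the time-one map. Shi \cite{Shi} obtained $C^1$ approximations of this kind for a different class of maps, the partially hyperbolic automorphisms of Heisenberg nilmanifolds. In the opposite direction, Tsujii and Zhang \cite{TZ} recently proved that, for generic volume preserving Anosov flows in dimension three, transitivity of the time-one map survives perturbations that are small in a $C^s$ topology with $s$ large. Here we settle both questions in the $C^1$ topology, for all Anosov flows in all dimensions. Our perturbations oscillate at a very small scale, and we claim nothing about finer topologies.

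Our construction has some resemblance to the way Andersson and Gan \cite{AG} prove transitivity for conservative diffeomorphisms isotopic to Anosov on the three-torus. They cover the manifold by finitely many boxes of a one dimensional foliation, note that an iterated transverse disk returns to some box in several sheets, and connect the sheets along leaves. The resulting loops force two invariant open sets to intersect. We use boxes and returning sheets for the opposite purpose. Our foliation is the one by orbits, and we slide the sheets along the connecting segments until they lie next to the faces of the boxes, which closes up an invariant open set. A forced intersection is what could prevent this, so the role of their intersection lemma is taken by a non-intersection statement, Lemma \ref{chase}. No result of \cite{AG} is needed in the proof.

Two ideas are borrowed. We pass from a high iterate to the map itself with the topological towers of Bonatti and Crovisier \cite{BC}. We make the derivative along orbits close to one by an averaging trick from one dimensional dynamics, due to Deroin, Kleptsyn and Navas \cite{DKN, Navas}.

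\section{The result}

Let $M$ be a closed connected manifold and $X$ a nowhere vanishing $C^\infty$ vector field on $M$, with flow $\varphi_t$. We say that a diffeomorphism $f$ is \emph{partially hyperbolic with center field $X$} if it commutes with every $\varphi_t$ and there is a continuous $Df$-invariant splitting $TM = E^s \oplus \R X \oplus E^u$ such that
\[
\|Df^{n_0}|_{E^s}\| < \tfrac12 \quad \text{and} \quad \|Df^{-n_0}|_{E^u}\| < \tfrac12
\]
for some $n_0 \geq 1$.

\begin{theorem}\label{main}
Let $f : M \to M$ be a $C^\infty$ partially hyperbolic diffeomorphism with center field $X$. Then there are $C^\infty$ functions $\omega : M \to \R$, of arbitrarily small $C^1$ norm, such that the diffeomorphism
\[
x \mapsto \varphi_{\omega(x)}(f(x))
\]
satisfies Axiom A and the strong transversality condition, and has a non-empty attractor different from $M$. In particular, it is structurally stable and not transitive.
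\end{theorem}

\begin{corollary}\label{flows}
The time-one map of a $C^1$ Anosov vector field on a closed manifold is a $C^1$ limit of structurally stable, non-transitive, Axiom A diffeomorphisms.
\end{corollary}

For a $C^\infty$ field the corollary is the case $f = \varphi_1$ of the theorem. The general case follows because the Anosov property is open and the time-one map depends continuously on the field in the $C^1$ topology. Theorem \ref{main} also applies to every smooth automorphism of a principal circle bundle that covers an Anosov diffeomorphism.

\section{Some preliminaries}\label{preliminaries}

Apart from the basic theory of hyperbolic and partially hyperbolic sets, we quote three results.

\begin{theorem}[Bonatti and Crovisier \cite{BC}; see also \cite{Gutman}]\label{tower}
Let $f$ be a diffeomorphism of a closed manifold, without periodic points. For every $n \geq 1$ there is an open set $W$ that meets every orbit and is such that $\overline W, f(\overline W), \ldots, f^n(\overline W)$ are pairwise disjoint.
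\end{theorem}

\begin{theorem}[Erd\H{o}s and Lov\'asz \cite{EL}]\label{local lemma}
Consider finitely many events of probability at most $p$. Suppose that each is independent of the family formed by all the others, with at most $N \geq 1$ exceptions. If $4pN \leq 1$, then with positive probability none of them occurs.
\end{theorem}

\begin{theorem}[\cite{FS, Robinson}]\label{stability}
A diffeomorphism with hyperbolic chain recurrent set satisfies Axiom A. A diffeomorphism that satisfies Axiom A and the strong transversality condition is structurally stable.
\end{theorem}

Let $f$ be as in Theorem \ref{main}. The flow preserves $E^s$ and $E^u$, since it commutes with $f$. Hence $\varphi_{t_0} \circ f$ is partially hyperbolic with center field $X$ for all small $t_0$.

\begin{lemma}
For all but countably many $t_0$, the map $\varphi_{t_0} \circ f$ has no periodic points.
\end{lemma}

\begin{proof}
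Fix $k \geq 1$ and suppose that $f^k(x) = \varphi_t(x)$. The map that $\varphi_{-t} \circ f^k$ induces on a small transversal to $X$ has $x$ as a hyperbolic, hence isolated, fixed point. So $t$ is locally constant on the set $\{(x,t) : f^k(x) = \varphi_t(x)\}$, and takes only countably many values there. It suffices that $-kt_0$ avoid these values for every $k$.
\end{proof}

A small number $t_0$ can be absorbed into $\omega$, so \emph{we assume from now on that $f$ has no periodic points}.

Choose a continuous Riemannian norm $|\cdot|$ for which the splitting is orthogonal and $|X| = 1$. The construction has two parameters, $A \geq 1$ and $r > 0$. For $v = v^s + v^c + v^u$ put
\begin{equation}\label{norm}
\|v\|^2 = \frac{|v^s|^2 + |v^u|^2}{(Ar)^2} + \frac{|v^c|^2}{r^2}.
\end{equation}
Let $d$ be the associated distance. Balls, lengths and moduli of continuity refer to $d$ unless we mention the original metric. The field $Y = rX$ has unit norm, and we denote its flow by $\psi_t = \varphi_{rt}$. A \emph{segment} is an arc of an orbit of this flow, possibly reduced to a point.

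The following convention is in force throughout. A \emph{constant} is a positive number that depends on neither $A$ nor $r$. The words \emph{bounded}, \emph{Lipschitz} and \emph{equicontinuous} mean that the bound, the Lipschitz constant or the modulus of continuity depends on neither $A$ nor $r$. Each statement is made for every $A$ and all sufficiently small $r$, where the threshold may depend on $A$ and on the constants involved. We write $o(1)$ for a quantity that tends to zero, uniformly on $M$, as $r \to 0$ with $A$ fixed. For instance, points at bounded distance are $o(1)$ apart in the original metric. The value of $A$ is chosen only at the very end.

Let $\exp$ be the exponential map of some smooth metric. The \emph{chart at $x$} is
\[
\Theta_x(\xi,t,\zeta) = \psi_t\big(\exp_x(Ar(\xi + \zeta))\big), \qquad (\xi,t,\zeta) \in E^s_x \times \R \times E^u_x,
\]
where $E^s_x$ and $E^u_x$ carry the norm $|\cdot|$. We call $t$ the \emph{height}. Before rescaling, a bounded part of this chart has diameter $O(Ar)$, and the rescaling has distortion at most $A$. The continuity of the splitting and of the derivatives therefore gives the following facts.

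\begin{itemize}
\item[(P1)] On bounded sets, $\Theta_x$ is an embedding, it is bi-Lipschitz with constant $1 + o(1)$, and $Y = \partial/\partial t$.
\item[(P2)] Fix $k \in \Z$ and let $x'$ be at bounded distance from $f^k(x)$. On bounded sets, $\Theta_{x'}^{-1} f^k \Theta_x$ is $o(1)$-close to an affine map with linear part $(\xi,t,\zeta) \mapsto (F^s\xi, t, F^u\zeta)$. Up to isometries, $F^s$ and $F^u$ are the restrictions of $Df^k$ to $E^s_x$ and $E^u_x$. For $k=0$ this describes the changes of chart.
\item[(P3)] The maps $f^{\pm 1}$ are Lipschitz, and $\psi_t$ is $2$-Lipschitz for bounded $t$.
\end{itemize}

We fix a maximal $1$-separated set $\{x_i\} \subset M$ and write $(\xi_i,t_i,\zeta_i)$ for the coordinates in the chart at $x_i$. The closed unit balls around the $x_i$ cover $M$. By (P1), a ball of bounded radius contains a bounded number of the $x_i$.

For a function $\sigma : M \to \R$ we write $\psi_\sigma(x) = \psi_{\sigma(x)}(x)$. We call $\psi_\sigma$ a \emph{slide} if $\sigma$ is bounded and Lipschitz, and the slopes of all the functions $t \mapsto t + \sigma(\psi_t x)$ are at least some constant. A slide is a homeomorphism that preserves each orbit of the flow with its orientation. Compositions of slides are slides, and so are their conjugates by $f^{\pm1}$. The inverse of a slide, found by solving $t + \sigma(\psi_t x) = 0$, is also a slide. In particular, if $g = h \circ f$ for a slide $h$, then for each fixed $k$ the map $g^k$ is $f^k$ followed by a slide. It is thus $o(1)$-close to $f^k$ in the original metric.

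\section{A skeleton made of boxes}

Given $E \subset M$, we say that a path is \emph{$E$-ascending} if it is a finite concatenation of paths contained in $E$ and of segments run forward. It is \emph{$E$-descending} if the same holds with segments run backward. Pauses are allowed. For a closed set $Z$ we write $Z_a = \{x : d(x,Z) < a\}$.

\begin{lemma}\label{skeleton}
There are constants $c \leq 1$ and $C_0$ with the following property. For every constant $D \geq 1$ there are a constant $\eta \leq 1/10$ and a closed set $Z \subset M$ such that, for any path read in the chart at its initial point:
\begin{itemize}
\item[(a)] if it is $Z_\eta$-ascending and stays in $\{|\xi| \leq D,\ |t| \leq D,\ |\zeta| \leq \eta\}$, then its endpoint satisfies $t \geq c|\xi| - C_0$;
\item[(b)] if it is $(M \setminus Z)$-descending and stays in $\{|\xi| \leq \eta,\ |t| \leq D,\ |\zeta| \leq D\}$, then its endpoint satisfies $-t \geq c|\zeta| - C_0$.
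\end{itemize}
\end{lemma}

It is essential that $c$ and $C_0$ do not depend on $D$.

\begin{proof}
We shall choose $\alpha_i, \beta_i \in [3,4]$ and use the boxes
\[
R_i = \{ |\xi_i| \leq 3,\ |t_i| \leq \alpha_i,\ |\zeta_i| \leq \beta_i \} \subset B(x_i,7).
\]
The faces $t_i = \pm\alpha_i$ are the two \emph{lids} of $R_i$, and the face $|\zeta_i| = \beta_i$ is its \emph{wall}. Let $Z$ be the union of all lids and walls. The faces $|\xi_i| = 3$ are not included.

\emph{Choice of the lids.} By (P2), a lid has constant height, up to $o(1)$, in any chart centered at bounded distance from it. We choose the $\alpha_i$ one after another, asking that the numbers $\pm\alpha_i$ be at least $4\kappa$ away from the numbers $t_i(x_j) \pm \alpha_j$, for every earlier $j$ with $d(x_i,x_j) \leq 20$. There are boundedly many such $j$, so this is possible for some constant $\kappa \leq 1/10$. Put
\[
u = \dim E^u, \qquad c = \kappa/7, \qquad C_0 = 18(u+1).
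\]

\emph{Choice of the walls.} Let $D' = 2D + 10$. We claim that a constant $\eta \leq \kappa$ and the $\beta_i$ can be chosen so that, for every $x \in M$, at most $u$ indices $i$ satisfy
\begin{equation}\label{near wall}
d(x,x_i) \leq D' \quad \text{and} \quad \big| |\zeta_i(x)| - \beta_i \big| \leq 3\eta.
\end{equation}
Take the $\beta_i$ independent and uniformly distributed in $[3,4]$. For each set $I$ of $u+1$ indices whose centers are at mutual distance at most $2D'$, consider the event that some $x$ satisfies \eq{near wall} for all $i \in I$. Fix $j \in I$. By (P2) we have $|\zeta_i(x)| = |\zeta_j(x) - \zeta_j(x_i)| + o(1)$. So the event forces $(\beta_i)_{i \in I}$ to be within $4\eta$, in the maximum norm, of the image of a bounded ball of $\R^u$ under a $1$-Lipschitz map into $\R^{u+1}$. Its probability is therefore at most $C\eta$, where $C$ depends only on $D$ and $u$. Each set $I$ meets a bounded number of the others. The claim follows from Theorem \ref{local lemma} by taking $\eta$ small.

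\emph{Proof of} (a). Let $x$ be the initial point. We measure heights in the chart at $x$, and denote by $t(\ell)$ the height of the center of a lid $\ell$. Suppose that a segment runs forward from the $\eta$-neighborhood of a lid $\ell$ to that of a different lid $\ell'$. Then
\begin{equation}\label{climb}
t(\ell') - t(\ell) \geq \kappa.
\end{equation}
This is clear if the segment has length at least one. If it is shorter, the centers of the corresponding boxes are within distance $20$, so that $|t(\ell') - t(\ell)| \geq 3\kappa$. As $t(\ell') - t(\ell) \geq -2\eta - o(1) > -3\kappa$, we get \eqref{climb} again. Applied to a one-point segment, \eqref{climb} shows that the $\eta$-neighborhoods of distinct lids are disjoint.

Consider first an arc of our path that avoids the $\eta$-neighborhoods of the walls. Each of its pieces contained in $Z_\eta$ stays near a single lid. List these lids in order, delete immediate repetitions, and let $N$ be the length of the list. The coordinate $\xi$ is constant on segments and varies by at most $7$ near a given lid. By \eqref{climb}, the increments of the coordinates along the arc satisfy $|\delta\xi| \leq 7N$ and $\delta t \geq \kappa(N-1) - 1$. Hence
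\begin{equation}\label{free arc}
\delta t \geq c|\delta\xi| - 2.
\end{equation}

Now let $V_i$ be the closed $\eta$-neighborhood of the wall of $R_i$. If the path meets $V_i$, then $x$ satisfies \eqref{near wall}, because $|\zeta| \leq \eta$ along the path. So at most $u$ of the $V_i$ are met. Take the first one met and cut out the arc between the first and the last visit to it. Repeat with the rest of the path and the remaining $V_i$. At most $u$ arcs are cut out. The endpoints of each are at most $15$ apart, so each satisfies $\delta t \geq c|\delta\xi| - 16$. At most $u+1$ arcs remain. Their interiors avoid all the $V_i$, so by continuity they satisfy \eqref{free arc}. Adding up gives (a).

\emph{Proof of} (b). Choose $x_i$ within distance one of the initial point, and follow the path until it first reaches $\partial R_i$. Since $\xi$ varies by at most $2\eta$ along the whole path, we have $|\xi_i| < 3$ at that moment. The point reached thus belongs to $Z$. The path must have arrived there along a segment run backward, so the point is on the lower lid. During this step the height has dropped by at least one, and the path has stayed within distance $9$ of where the step began. Now repeat with a new box. After $N$ complete steps and a last incomplete one we have $t \leq -N + 9$ and $|\zeta| \leq 9(N+1)$. Therefore $-t \geq |\zeta|/9 - 10$, which implies (b).
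\end{proof}

We now fix
\[
D = (3C_0 + 2)/c,
\]
together with the corresponding $\eta$ and $Z$. A segment contained in $Z_\eta$ is $Z_\eta$-ascending even when run backward, and a segment disjoint from $Z$ is $(M \setminus Z)$-descending even when run forward. Lemma \ref{skeleton} therefore shows that
\begin{equation}\label{both}
\text{every segment of length } C_0 + 1 \text{ meets both } Z \text{ and } M \setminus Z_\eta.
\end{equation}
We also fix a constant integer $n$ such that, in the original metric, $Df^k|_{E^s}$ and $Df^{-k}|_{E^u}$ have norm at most $\eta/(2D)$ for all $k \geq n$.

Each half of Lemma \ref{skeleton} requires one coordinate to be nearly frozen. When two paths are linked by a high iterate of $f$, each of them freezes the required coordinate of the other.

\begin{lemma}\label{chase}
Fix $k \geq n$. Let $p : [0,1] \to M$ be $Z_\eta$-ascending and let $q : [0,1] \to M$ be $(M \setminus Z)$-descending. Suppose that $f^k(p(s)) = \psi_{\Delta(s)}(q(s))$ for a bounded continuous function $\Delta$. Then
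\[
\Delta(1) - \Delta(0) \geq \frac{d(q(0),q(1))}{2D} - D.
\]
\end{lemma}

\begin{proof}
We divide $[0,1]$ into stages. If a stage begins at $s_0$, let $(\xi,t,\zeta)$ be the coordinates of $p(s)$ in the chart at $p(s_0)$, and $(\xi',t',\zeta')$ those of $q(s)$ in the chart at $q(s_0)$. The stage is complete, and the next one begins, when
\[
m = \max\{ |\xi|, |t|, |\zeta'|, |t'| \}
\]
first reaches $D$. There are finitely many stages, by uniform continuity of the paths.

As long as $|\zeta|, |\xi'| \leq \eta$ within a stage, (P2) gives
\[
\xi' = F^s\xi + o(1), \quad \zeta = (F^u)^{-1}\zeta' + o(1), \quad \Delta(s) - \Delta(s_0) = t - t' + o(1).
\]
By the choice of $n$, the first two relations yield $|\zeta|, |\xi'| \leq \eta/2 + o(1)$. By continuity, all of this holds during the entire stage. Lemma \ref{skeleton} now gives $t \geq c|\xi| - C_0$ and $-t' \geq c|\zeta'| - C_0$. In particular $t \geq |t| - 2C_0$ and $-t' \geq |t'| - 2C_0$, and altogether
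\[
t - t' \geq cm - 3C_0.
\]
So $\Delta$ increases by at least one in a complete stage, and decreases by at most $3C_0 + 1$ in the last, incomplete one. If there are $N$ complete stages, then $\Delta(1) - \Delta(0) \geq N - 3C_0 - 1$, while $d(q(0),q(1)) \leq 2D(N+1)$. The lemma follows since $3C_0 + 2 \leq D$.
\end{proof}

\section{Invariant open sets}

We first show that a high iterate of a neighborhood of $Z$ can be slid back into a thinner neighborhood, with nothing being moved far from the places where it is needed.

\begin{lemma}\label{sliding}
Fix $k \geq n$ and constants $a < a' \leq \eta$ and $b' < b$. Let $G = h_0 \circ f^k$, where $h_0$ is a slide. Then there is a slide $h = \psi_\sigma$ such that
\[
h(G(Z_a)) \subset Z_b,
\]
and every point with $\sigma \neq 0$ is at bounded distance from $G(Z_{a'}) \setminus Z_{b'}$.
\end{lemma}

\begin{proof}
We construct the graph of $-\sigma$ in $M \times \R$, on which we use the sum of the two distances. To $z = (y,e)$ we associate the point $q(z) = \psi_{-e}(y)$. The maps
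\[
T_{\alpha,\beta}(y,e) = (\psi_\alpha y,\ e + \alpha + \beta)
\]
form an action of $\R^2$. They move $y$ forward by $\alpha$ and $q$ backward by $\beta$. Put
\begin{align*}
\Omega &= \{ z : y \in G(Z_a),\ q(z) \notin Z_b \}, \\
\Omega' &= \{ z : y \in G(Z_{a'}),\ q(z) \notin Z_{b'} \}.
\end{align*}
The graph has to avoid $\Omega$. Let $\cS$ be the set of points that can be reached from $\{e \geq 0\}$ by a finite concatenation of paths in $\Omega'$ and of paths $s \mapsto T_{s\alpha,s\beta}(z)$, $s \in [0,1]$, with $\alpha,\beta \geq 0$.

\medskip
{\bf Claim:} There is a constant $C_1$ such that $\cS \subset \{e > -C_1\}$. If $(y,e) \in \cS$ and $e<0$, then $y$ is at bounded distance from $G(Z_{a'}) \setminus Z_{b'}$.
\medskip

Consider a path as above that ends at a point with $e < 0$. After discarding an initial part, we may assume that it starts at $(y_0,0)$ and that $e<0$ afterwards. Its first piece lies in $\Omega'$, since $e$ does not decrease on pieces of the other kind. Hence $y_0 \in G(Z_{a'}) \setminus Z_{b'}$.

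Along the path, $p = G^{-1}(y)$ is $Z_\eta$-ascending and $q$ is $(M \setminus Z)$-descending. Writing $h_0^{-1} = \psi_{\sigma_0}$, we have $f^k(p) = \psi_\Delta(q)$ with $\Delta = e + \sigma_0(y)$. Let $C$ be a constant bound for $|\sigma_0|$ and put $C_1 = 2C + D + 1$. As long as $e \geq -C_1$, the function $\Delta$ is bounded, and Lemma \ref{chase} gives
\[
0 \geq e \geq \frac{d(y_0,q)}{2D} - C_1 + 1.
\]
So $e$ never reaches $-C_1$, and $d(y_0,q) \leq 2DC_1$. The claim follows.

We now turn the boundary of $\cS$ into a Lipschitz graph. Define
\begin{align*}
\Phi(z) &= \min\{1, \dist(z, \cS^c)\} - \min\{1, \dist(z,\cS)\}, \\
\Phi^*(z) &= \sup_{\alpha,\beta \geq 0} \Phi(T_{-\alpha,-\beta}\, z).
\end{align*}
Both functions equal $1$ for $e \geq 1$ and $-1$ for $e \leq -C_1 - 1$. On $\{e \leq 2\}$ only bounded $\alpha,\beta$ matter in the supremum, and for these $T_{\pm\alpha,\pm\beta}$ is $2$-Lipschitz. So $\Phi^*$ is Lipschitz. Moreover $\Phi^* \geq \Phi$, and $\Phi^* \circ T_{\alpha,\beta} \geq \Phi^*$ for $\alpha,\beta \geq 0$.

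For $\alpha,\beta \geq 0$, the homeomorphism $T_{\alpha,\beta}$ maps $\cS$ into $\cS$. So if $z \notin \inter\cS$, then $z' = T_{-\alpha,-\beta}\,z \notin \inter\cS$, and $\dist(z,\cS) \leq 2\dist(z',\cS)$ for the relevant $\alpha,\beta$. Therefore
\begin{equation}\label{outside}
\Phi^*(z) \leq \Phi(z)/2 \quad \text{for } z \notin \inter\cS.
\end{equation}
In particular, $\Phi^*$ vanishes on $\partial\cS$.

Since $G^{-1}$ is Lipschitz, there is a constant $\delta \leq 1$ such that $\Omega'$ contains the $\delta$-ball around any $z \in \Omega$ with $|e| \leq C_1 + 1$. This ball is path connected, so it is either contained in $\cS$ or disjoint from it. Using $\Phi^* \geq \Phi$ in the first case and \eqref{outside} in the second, we get $|\Phi^*(z)| \geq \delta/2$. Consequently the function
\[
\Xi(y,e) = \Phi^*(y,e) + \nu e, \qquad \nu = \frac{\delta}{4(C_1+1)},
\]
has no zero in $\Omega$.

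The function $\Xi$ is Lipschitz, say with constant $C_2$, and satisfies $\Xi \circ T_{\alpha,\beta} \geq \Xi + \nu(\alpha + \beta)$ for $\alpha,\beta \geq 0$. The case $\alpha = 0$ shows that the equation $\Xi(y,-\sigma(y)) = 0$ defines a unique function $\sigma$, which is bounded and Lipschitz. The case $\beta = 0$ gives $\Xi(\psi_\alpha y, \alpha - \sigma(y)) \geq \nu\alpha$, whence
\[
\alpha + \sigma(\psi_\alpha y) - \sigma(y) \geq \nu\alpha/C_2.
\]
So $h = \psi_\sigma$ is a slide. As $h(y) = q(y,-\sigma(y))$ and $(y,-\sigma(y)) \notin \Omega$, we have $h(G(Z_a)) \subset Z_b$. Finally, if $\sigma(y) \neq 0$, then $(y,0) \notin \partial\cS$. In that case $(y,e) \in \cS$ for some $e<0$, and the claim applies.
\end{proof}

Lemma \ref{sliding} already produces an attractor for $f^n$ followed by a slide. To obtain one for $f$ itself, we apply the lemma to the returns to a tower, one return time after another.

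\begin{lemma}\label{trap}
There are a slide $h$, a Lipschitz function $L : M \to [0,1]$, and constants $K \in \Z$ and $S$ such that, with $g = h \circ f$:
\begin{itemize}
\item[(a)] if $L(x) > 0$, then $L(g^m x) = 1$ for all $m \geq K$;
\item[(b)] $L$ takes both values $0$ and $1$ on every segment of length $S$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $W$ be given by Theorem \ref{tower} for our constant $n$. By compactness, $M = \bigcup_{j=1}^K f^{-j}(W)$ for some $K$. Choose open sets
\[
W \Subset W_K \Subset \cdots \Subset W_1 \Subset W_0
\]
such that $W_0 \cap f^{-j}(W_0) = \emptyset$ for $0<j<n$. None of these objects depends on $A$ or $r$. Choose also constants
\[
b_0 < b_1 < \cdots < b_K = \eta/2, \qquad 3\eta/4 = a_K < \cdots < a_1 < a_0 = \eta.
\]
For $k = 0, \ldots, K$ we construct a map $g_k$, equal to $f$ followed by a slide, such that
\begin{equation}\label{returns}
g_k^j\big( Z_{a_k} \cap W_k \cap f^{-j}(W_k) \big) \subset Z_{b_k} \quad \text{for } 1 \leq j \leq k.
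\end{equation}
For $k<n$ the condition is empty and we take $g_k = f$.

Let $k \geq n$. Apply Lemma \ref{sliding} to $G = g_{k-1}^k$, with $(a,a',b,b') = (a_k,a_{k-1},b_k,b_{k-1})$, to get a function $\sigma$. Independently of $A$ and $r$, choose an open set $W'$ with $W_k \Subset W' \Subset W_{k-1}$, and a smooth function $\chi : M \to [0,1]$ that is supported in $W' \cap f^k(W')$ and equals one near $\overline{W_k} \cap f^k(\overline{W_k})$. The Lipschitz constant of $\chi$ for $d$ is $o(1)$, so $\psi_{\chi\sigma}$ is a slide. Put $g_k = \psi_{\chi\sigma} \circ g_{k-1}$.

\medskip
{\bf Claim:} If $\chi(y)\sigma(y) \neq 0$, then $f^{-i}(y) \notin W'$ for $0<i<k$.
\medskip

Suppose otherwise, so that $y$, $f^{-i}(y)$ and $f^{-k}(y)$ all lie in $W'$. By Lemma \ref{sliding}, there is $x \in Z_{a_{k-1}}$ such that $g_{k-1}^k(x)$ is outside $Z_{b_{k-1}}$ and at bounded distance from $y$. In the original metric, $x$ is $o(1)$-close to $f^{-k}(y)$, and $x' = g_{k-1}^{k-i}(x)$ is $o(1)$-close to $f^{-i}(y)$. Hence $x$, $f^{k-i}(x)$, $x'$ and $f^i(x')$ lie in $W_{k-1}$. By \eqref{returns} for $k-1$, we get first $x' \in Z_{b_{k-1}} \subset Z_{a_{k-1}}$ and then $g_{k-1}^i(x') \in Z_{b_{k-1}}$. This contradiction proves the claim.

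Now let $x \in W_k$ and $0<i<k$. The point $y = g_{k-1}^i(x)$ has $f^{-i}(y) \in W'$, so $\psi_{\chi\sigma}$ does not move it. Therefore $g_k^i(x) = g_{k-1}^i(x)$ for all $i<k$, which gives \eqref{returns} for $j<k$. If moreover $f^k(x) \in W_k$, then $\chi(Gx) = 1$ and $g_k^k(x) = \psi_\sigma(Gx)$. This gives \eqref{returns} for $j = k$ and completes the induction.

Put $g = g_K$ and $O = W_K \cap Z_{3\eta/4}$. Define the Lipschitz functions
\[
v(x) = \min\Big\{1, \frac{4}{\eta}\, d(x, M \setminus O)\Big\}, \qquad L(x) = \max_{0 \leq i < K} v(g^{-i}x).
\]
Observe that $v = 1$ at the points of $Z_{\eta/2}$ that are at bounded distance from $W$. For any $x \in O$ there is $j \in [1,K]$ with $f^j(x) \in W$, and then $v(g^j x) = 1$ by \eqref{returns}. So once an orbit of $g$ has met $O$, it visits $\{v = 1\}$ at least once in every $K$ consecutive later iterates. This proves (a).

For (b), let $J$ be a segment of length $S$ and let $x \in J$. If the constant $S$ is large, then $g^j(J)$ has length at least $C_0+1$ for $|j| \leq K$. Choose $i \in [0,K-1]$ with $f^{-i}(x) \in W$. By \eqref{both}, the segment $g^{-i}(J)$ contains a point of $Z$. There $v = 1$, so $L$ takes the value $1$ on $J$.

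Next choose $j \in [1,K]$ with $f^j(x) \in W$. By \eqref{both}, there is $y \in g^j(J) \setminus Z_\eta$. We assert that no point $g^{-m}(y)$, $m \geq 0$, belongs to $O$. If one did, the least such $m$ would satisfy $1 \leq m \leq K$, because every point of $O$ returns to $O$ within $K$ iterates. Since $y$ is at bounded distance from $W$, we would have $f^m(g^{-m}y) \in W_K$, and \eqref{returns} would give $y \in Z_{\eta/2}$, which is false. Hence $L$ vanishes at $g^{-j}(y) \in J$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $g$, $L$, $K$ and $S$ be as in Lemma \ref{trap}, and write $g(x) = \psi_{\tau(x)}(f(x))$, with $\tau$ bounded and Lipschitz. By \eqref{norm}, the derivative of $r\tau$ along $E^s \oplus E^u$ is $O(1/A)$ in the original metric. Its derivative along $X$ need not be small, and we correct this by changing the length element on the orbits. Fix a small $\epsilon > 0$. From now on, constants and moduli of continuity may depend on $\epsilon$.

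\begin{lemma}\label{slow}
There are a bounded equicontinuous function $\tau_*$ and an equicontinuous surjection $L_* : M \to [0,1]$ such that $g_*(x) = \psi_{\tau_*(x)}(f(x))$ is a homeomorphism, $g_*^{\pm1}$ are equicontinuous, and:
\begin{itemize}
\item[(a)] if $L_*(x) > 0$, then $L_*(g_*^m x) = 1$ for all $m \geq K$;
\item[(b)] the slopes of $\tau_*$ along $Y$ lie in $[e^{-\epsilon} - 1, e^{\epsilon} - 1]$;
\item[(c)] $Y\tau_* = e^{-\epsilon} - 1$ on $\{L_* \circ g_*^{-K} > 0\}$, and $Y\tau_* = e^{\epsilon} - 1$ on $\{L_* \circ g_*^{K} < 1\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\lambda = L(1-L)$. Suppose that $L$ varies by $\delta$ on a segment $J$. Since $L$ is Lipschitz, it lies in $[\delta/4, 1 - \delta/4]$ on a subsegment whose length is at least a constant times $\delta$. Hence, for some constant $c_1$,
\begin{equation}\label{mass}
\int_J \lambda \geq c_1\delta^2.
\end{equation}
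By Lemma \ref{trap}(b), the function $\bar\lambda(x) = \int_{-S}^0 \lambda(\psi_s x)\,ds$ is at least $c_1$. So
\[
\theta_0(x) = \int_0^S \frac{1}{\bar\lambda(\psi_t x)} \int_{t-S}^0 \lambda(\psi_s x)\,ds\,dt
\]
is bounded and Lipschitz. Differentiating along the flow, we find
\[
1 + Y\theta_0 = \rho, \qquad \text{where} \quad \rho(x) = \lambda(x) \int_0^S \frac{dt}{\bar\lambda(\psi_t x)}.
\]
Note that $\rho \geq \lambda$, and that $\rho$ vanishes wherever $L$ is $0$ or $1$.

Write $g^k(x) = \psi_{\tau_k(x)}(f^k x)$ for $k \in \Z$, where $\tau_0 = 0$ and $\tau_{k+1} = \tau_k + \tau \circ g^k$. Let the weights $w_k$ be proportional to $e^{-\epsilon|k|}$ and have sum one. Define
\[
\theta = \sum_{k \in \Z} w_k \big(\tau_k + \theta_0 \circ g^k\big), \qquad H = \psi_\theta.
\]
The function in parentheses is bounded by $C(1+|k|)$ and has Lipschitz constant at most $C^{1+|k|}$, for a constant $C$. So $\theta$ is bounded and equicontinuous. If $J$ is the segment from $x$ to $x' = \psi_s(x)$, with $s \geq 0$, then
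\begin{equation}\label{new length}
s + \theta(x') - \theta(x) = \mu(J), \qquad \text{where} \quad \mu(J) = \sum_{k \in \Z} w_k \int_{g^k(J)} \rho.
\end{equation}
Thus $H$ maps each orbit monotonically onto itself, and it takes $J$ onto a segment of length $\mu(J)$. Two points have the same image exactly when they are joined by a segment with $\mu = 0$.

Replacing $J$ by $g(J)$ in \eqref{new length} replaces $w_k$ by $w_{k-1}$. Therefore
\begin{equation}\label{ratio}
e^{-\epsilon}\mu(J) \leq \mu(g(J)) \leq e^{\epsilon}\mu(J).
\end{equation}
If $L \circ g^{-K} > 0$ on $J$, then $L = 1$ on $g^k(J)$ for all $k \geq 0$. Only the terms with $k<0$ contribute, and the first inequality in \eqref{ratio} is an equality. If $L \circ g^K < 1$ on $J$, then $L = 0$ on $g^k(J)$ for all $k \leq 0$, and the second inequality is an equality.

\medskip
{\bf Claim:} Let $F : M \to \R$ be equicontinuous. Suppose that its variation between the endpoints of any segment $J$ is at most $C(\mu(J) + \mu(J)^{1/2})$, for a constant $C$. Then $F = F_* \circ H$ for an equicontinuous function $F_*$.
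\medskip

The function $F$ is constant on the fibers of $H$, so $F_*$ is well defined. Let $y = H(x)$, let $y'$ be close to $y$, and put $x' = \psi_{-\theta(x)}(y')$. Then $d(x,x') \leq 2d(y,y')$ and $H(x') = \psi_{\theta(x') - \theta(x)}(y')$. So $y' = H(x'')$ for a point $x''$ joined to $x'$ by a segment with $\mu = |\theta(x') - \theta(x)|$. Both $|F(x) - F(x')|$ and $|F(x') - F(x'')|$ are then uniformly small, and the claim is proved.

By \eqref{mass}, the claim applies to $L$, and we get $L = L_* \circ H$. It also applies to $\tau + \theta \circ g - \theta$, whose increment along $J$ is $\mu(g(J)) - \mu(J)$ by \eqref{new length}. We write this function as $\tau_* \circ H$, which gives $H \circ g = g_* \circ H$. Properties (b) and (c) are now \eqref{ratio} and its two cases of equality. By (b), the equation $t + \tau_*(\psi_t f^{-1} y) = 0$ has a unique solution $t$, which is bounded and depends equicontinuously on $y$. So $g_*$ is a homeomorphism and $g_*^{\pm 1}$ are equicontinuous. Finally, (a) and the surjectivity of $L_*$ follow from Lemma \ref{trap}.
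\end{proof}

It remains to smooth $\tau_*$. Using the charts at the points $x_i$, take a smooth Lipschitz partition of unity $\{\chi_i\}$ subordinate to the balls $B(x_i,2)$. For a small constant $\delta$, let $\tau^{(i)}$ be the convolution of $\tau_*$, in the chart at $x_i$, with a standard mollifier of radius $\delta$. Put
\[
\ttau = \sum_i \chi_i \tau^{(i)}, \qquad \omega = r\ttau, \qquad \tg(x) = \psi_{\ttau(x)}(f(x)) = \varphi_{\omega(x)}(f(x)).
\]
Then $\ttau$ is smooth, bounded and Lipschitz, with a Lipschitz constant that depends on $\delta$. We have
\[
Y\ttau = \sum_i \chi_i\, Y\tau^{(i)} + \sum_i (Y\chi_i)(\tau^{(i)} - \tau_*).
\]
Since $Y = \partial/\partial t$ in each chart, the first sum at $x$ is an average of values of $Y\tau_*$ on $B(x,2\delta)$. By equicontinuity and bounded overlap, the second sum and $\ttau - \tau_*$ tend to zero with $\delta$, uniformly in $A$ and $r$. For small $\delta$ we have $1 + Y\ttau > 0$, so $\tg$ is a diffeomorphism. As $g_*^{\pm1}$ are equicontinuous, $\tg^m$ is uniformly close to $g_*^m$ for $|m| \leq 2K$.

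Let $N = \{L_* \geq 1/3\}$. By the above and Lemma \ref{slow}, we can fix the constant $\delta$ so that
\begin{itemize}
\item[(i)] $|Y\ttau| \leq 2\epsilon$ on $M$;
\item[(ii)] $\tg^m(N) \subset \{L_* > 2/3\}$ for $K \leq m \leq 2K$, and hence for all $m \geq K$;
\item[(iii)] $Y\ttau(x) < 0$ if $\tg^{-K}(x) \in N$, and $Y\ttau(x) > 0$ if $\tg^{K}(x) \notin N$.
\end{itemize}

All constants are now fixed. Let $C$ be a constant that bounds both $|\ttau|$ and the Lipschitz constant of $\ttau$. By \eqref{norm} and (i),
\[
|\omega| \leq Cr, \qquad |X\omega| = |Y\ttau| \leq 2\epsilon, \qquad |D\omega(v)| \leq \frac{C}{A}|v| \quad \text{for } v \in E^s \oplus E^u.
\]
We choose $A \geq C/\epsilon$, and then $r \leq \epsilon/C$ small enough for all the preceding statements. The $C^1$ norm of $\omega$ in the original metric is at most $4\epsilon$. In particular, for small $\epsilon$, the map $\tg$ is partially hyperbolic. Since
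\begin{equation}\label{center derivative}
D\tg\, X = (1 + Y\ttau)\, X \circ \tg,
\end{equation}
its splitting has the form $\tilde E^s \oplus \R X \oplus \tilde E^u$.

Let $\Lambda^+$ be the set of points whose whole orbit under $\tg$ lies in $N$, and $\Lambda^-$ the set of points whose orbit never meets $N$. The set $N$ is compact, non-empty and different from $M$. By (ii), $\Lambda^+$ is a non-empty attractor whose basin is the open set $M \setminus \Lambda^-$. The chain recurrent set is therefore contained in the disjoint union of the compact sets $\Lambda^+$ and $\Lambda^-$. This union is not $M$, which is connected, so $\tg$ is not transitive.

By (iii) and \eqref{center derivative}, the bundle $\R X$ is uniformly contracted on $\Lambda^+$ and uniformly expanded on $\Lambda^-$. Both sets are hyperbolic, so $\tg$ satisfies Axiom A by Theorem \ref{stability}. At a point of $\Lambda^-$, the stable and unstable manifolds are transverse by hyperbolicity. Any other point converges to $\Lambda^+$ under forward iteration. Its stable manifold is then tangent to $\tilde E^s \oplus \R X$, while the tangent space of its unstable manifold contains $\tilde E^u$. So the strong transversality condition holds, and $\tg$ is structurally stable by Theorem \ref{stability}. Since $\epsilon$ can be taken arbitrarily small, Theorem \ref{main} is proved.

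\begin{thebibliography}{99}

\bibitem{AG} M. Andersson and S. Gan, \emph{Transitivity of conservative diffeomorphisms isotopic to Anosov on $\mathbb{T}^3$}, arXiv:1503.06501.

\bibitem{BC} C. Bonatti and S. Crovisier, \emph{R\'ecurrence et g\'en\'ericit\'e}, Invent. Math. 158 (2004), 33--104.

\bibitem{BD} C. Bonatti and L. J. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. 143 (1996), 357--396.

\bibitem{BG} C. Bonatti and N. Guelman, \emph{Axiom A diffeomorphisms derived from Anosov flows}, J. Mod. Dyn. 4 (2010), 1--63.

\bibitem{DKN} B. Deroin, V. Kleptsyn and A. Navas, \emph{Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire}, Acta Math. 199 (2007), 199--262.

\bibitem{EL} P. Erd\H{o}s and L. Lov\'asz, \emph{Problems and results on 3-chromatic hypergraphs and some related questions}, in: Infinite and Finite Sets, North-Holland, 1975, 609--627.

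\bibitem{FS} J. Franke and J. Selgrade, \emph{Hyperbolicity and chain recurrence}, J. Differential Equations 26 (1977), 27--36.

\bibitem{GPS} M. Grayson, C. Pugh and M. Shub, \emph{Stably ergodic diffeomorphisms}, Ann. of Math. 140 (1994), 295--329.

\bibitem{Gutman} Y. Gutman, \emph{Mean dimension and Jaworski-type theorems}, Proc. Lond. Math. Soc. 111 (2015), 831--850.

\bibitem{Navas} A. Navas, \emph{Sur les rapprochements par conjugaison en dimension 1 et classe $C^1$}, Compos. Math. 150 (2014), 1183--1195.

\bibitem{PP} J. Palis and C. Pugh, \emph{Fifty problems in dynamical systems}, in: Dynamical Systems, Warwick 1974, Lecture Notes in Math. 468, Springer, 1975, 345--353.

\bibitem{Robinson} C. Robinson, \emph{Structural stability of $C^1$ diffeomorphisms}, J. Differential Equations 22 (1976), 28--73.

\bibitem{Shi} Y. Shi, \emph{Partially hyperbolic diffeomorphisms on Heisenberg nilmanifolds and holonomy maps}, C. R. Math. Acad. Sci. Paris 352 (2014), 743--747.

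\bibitem{TZ} M. Tsujii and Z. Zhang, \emph{Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow}, arXiv:2604.18891.

\end{thebibliography}

\end{document}
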